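\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\glh}{\widehat{\mathfrak{gl}}}
\newcommand{\slh}{\widehat{\mathfrak{sl}}}
\newcommand{\Y}{\mathcal Y}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\Co}{\mathcal C}
\newcommand{\M}{\mathfrak M}
\newcommand{\bv}{\mathbf v}
\newcommand{\ve}{\varepsilon}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\no}[1]{{:}#1{:}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lt}{lt}
\DeclareMathOperator{\eu}{eu}
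\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title{Affine Yangians and the AGT correspondence on $\C^2/\Z_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Belavin--Feigin and Nishioka--Tachikawa for the pure $U(r)$ gauge theory on $\C^2/\Z_p$, for all $r\geq1$, $p\geq 2$, all framings, and generic equivariant parameters.

We show that the commutant of $\glh_r$ in the product of a $\glh_r$ current algebra and $pr$ complex fermions acts irreducibly on the equivariant cohomology of the instanton moduli spaces. The fundamental classes form a Whittaker vector, and its norm gives the Nekrasov partition function.

The link between the two sides is an action of the affine Yangian, which we obtain from the evaluation map by fusing currents.
\end{abstract}

\maketitle

\section{Introduction}
The AGT correspondence, \cite{AGT}, predicts that instanton partition functions are conformal blocks. For the pure $U(r)$ theory on $\C^2$ this is a theorem. The $W$-algebra of $\gl_r$ acts on the equivariant cohomology of the moduli spaces, and the fundamental classes form a Whittaker vector, \cite{SV}, \cite{MO}, see also \cite{BFN}.

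An extension to the orbifold $\C^2/\Z_p$ was proposed in \cite{BF} and \cite{NT}. It says that the $W$-algebra has to be replaced with
\begin{align}\label{Arp}
\mathcal H\times(\slh_p)_r\times\frac{(\slh_r)_\kappa\times(\slh_r)_p}{(\slh_r)_{\kappa+p}},\qquad \kappa+r=-\frac{p\,\ve_2}{\ve_1+\ve_2},
\end{align}
where $\mathcal H$ is a Heisenberg algebra and $\ve_1,\ve_2$ are the equivariant parameters of $\C^2$.

We recall what is known. The factor $(\slh_p)_r$ acts by the construction of \cite{N1}, and this action extends to the affine Yangian, \cite{V}. Rank $r=1$, where the last factor is trivial, is treated in \cite{PSS}. For $r=p=2$ the last factor is essentially the super Virasoro algebra. Much is known in this case through the resolved space, \cite{BMT}, \cite{BBFLT}, \cite{BS}, and wall-crossing, \cite{O}. Other cases were tested in low degrees and on the level of characters, \cite{W}, \cite{ABT}. To our knowledge, for general $r$ and $p$ neither the action of the last factor nor the formula for the partition function has been established.

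\medskip

In this paper, we establish both. We work with the commutant $\Co$ of the diagonal $\glh_r$ in the product of a $\glh_r$ current algebra of level $\kappa$ and the Fock space $\F$ of $pr$ complex fermions. By the conformal embedding of \cite{F}, $\Co$ is an extension of the algebra \eqref{Arp}. It acts on the spaces of singular vectors in $M_\lambda\otimes\F$, where $M_\lambda$ is a Verma module. We identify these spaces with the equivariant cohomology of the moduli spaces $\M(\bv)$ of instantons on $\C^2/\Z_p$, see Theorem \ref{T2}. Then we show that the projection $g_\bv$ of the Whittaker vector of $M_\lambda$ is, up to sign, the fundamental class. In particular,
\begin{align*}
\int_{\M(\bv)}1=(-1)^{\frac12\dim\M(\bv)}\,(g_\bv,g_\bv),
\end{align*}
see Theorem \ref{T3}.

\medskip

Our method comes from the evaluation map for quantum toroidal algebras in the form given in \cite{BM}, which builds on \cite{M} and \cite{FJM}. There, an affine algebra is enlarged by a Heisenberg current, a missing node of the Dynkin diagram is realized by a fused current, and the relations close when the level is tied to the parameters of the toroidal algebra. We use the same mechanism in the additive setting. The evaluation map, \cite{G}, \cite{K1}, gives an action of the affine Yangian on free fermions, but only for one value of $\ve_1/\ve_2$. Removing a node by fusion raises $\kappa$ by one and so changes this value. We reach infinitely many values in this way, and interpolation gives all of them, see Theorem \ref{T1}.

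Several other ideas are borrowed. Fusion as a limit of the spectral flow is due to \cite{FJMM}. For $p\geq3$, homomorphisms which remove a node of the affine Yangian, and maps to cosets, were constructed in \cite{Ue1}, \cite{Ue2}, and Theorem \ref{T1} is close to these results. Related Yangian actions appear in \cite{U}, \cite{K2}, \cite{KN}, and the relation of such cosets to the matrix extended $W_{1+\infty}$ algebra is discussed in \cite{EP}. Projections of affine Whittaker vectors were used for $p=1$ in \cite{BFT}. Our main contributions are Theorems \ref{T2} and \ref{T3}.

We consider only generic parameters and the theory without matter. Matter fields require the matrix elements of the Ext operators, which we do not study here.

\medskip

The text is arranged as follows. In Section \ref{secY} we recall the evaluation map and write the Yangian operators in terms of fermions. In Section \ref{secF} we prove the relations using fused currents. In Section \ref{secC} we study the modules over the coset. In Section \ref{secI} we compare them with the cohomology. Appendix \ref{appA} contains two computations with fermions, and Appendix \ref{appB} two computations with fixed points.

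\section{Affine Yangian and free fermions}\label{secY}
Assume $r\geq1$ and $p\geq2$. In this section, we define the operators which will be matched with the geometric ones.

\subsection{The relations}
Fix $\tau\in\C$. Let
\begin{align*}
\phi_0(t)=\frac{t+1}{t-1},\quad \phi_1(t)=\frac{t}{t+1},\quad \phi_{-1}(t)=\frac{t-1}{t},\qquad \varphi_{ij}(t)=\prod_{k\in\Z}\phi_{j+kp-i}(t+k\tau),
\end{align*}
where $i,j\in\Z$ and $\phi_k=1$ for $|k|>1$. Given operators $x^\pm_{i,m},h_{i,m}$, $m\geq0$, we set $x_i^\pm[z^m]=x^\pm_{i,m}$, $h_i[z^m]=h_{i,m}$, and extend this linearly to $f\in\C[z]$. Let $h_i(u)=1+\sum_m h_{i,m}u^{-m-1}$. Rational functions of $u$ are expanded in $u^{-1}$.

\begin{dfn}
A \emph{$\Y_p(\tau)$-module} is a vector space with operators $x^\pm_{i,m},h_{i,m}$, $i\in\Z$, $m\geq 0$, such that $x^\pm_{i+p}[f(z)]=x_i^\pm[f(z-\tau)]$, $h_{i+p}(u)=h_i(u+\tau)$, and
\begin{align}
&[x_i^+[f],x_j^-[g]]=\delta_{i,j}h_i[fg]\qquad(|i-j|<p),\label{Y1}\\
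&h_i(u)\,x_j^\pm[f]\,h_i(u)^{-1}=x_j^\pm[\varphi_{ij}(u-z)^{\pm1}f].\label{Y2}
\end{align}
If $p\geq3$, we also require
\begin{align}\label{Y3}
x_i^+[(z+1)f]\,x^+_{i+1}[g]-x_i^+[f]\,x_{i+1}^+[zg]=x^+_{i+1}[g]\,x^+_i[zf]-x^+_{i+1}[zg]\,x_i^+[f],
\end{align}
and the same relation for $x^-$ with the order of factors reversed in each product.
\end{dfn}

These are the only relations of the affine Yangian of $\slh_p$ that we need. We have set $\hbar=1$ and shifted the spectral parameter at each node, so that the second parameter enters through the periodicity.

Let $T_i=h_{i,1}-\frac12h_{i,0}^2$. By \eqref{Y2}, we have $[T_i,x_j^\pm[f]]=\pm x_j^\pm[cf]$, where $c(z)$ is the coefficient of $u^{-2}$ in $\log\varphi_{ij}(u-z)$. The functions $\phi_0,\phi_1,\phi_{-1}$ contribute $2z$, $-z+\frac12$, $-z-\frac12$, respectively. In particular,
\begin{align}\label{higher}
x^\pm_{i,m}=(\pm\tfrac12\ad T_i)^m x^\pm_{i,0},\qquad h_{i,m}=[x^+_{i,m},x^-_{i,0}].
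\end{align}
Thus a $\Y_p(\tau)$-module structure is determined by the operators $x^\pm_{i,0}$ and $T_i$.

\subsection{The evaluation map}
Let $\glh_n(k)$ be the affine Lie algebra with the bracket
\begin{align*}
[X(s),X'(s')]=[X,X'](s+s')+s\delta_{s+s',0}\,(k\tr XX'+\tr X\tr X').
\end{align*}
We label its generators by pairs of integers. If $X_{ab}$, $1\leq a,b\leq n$, are the matrix units, we set
\[
X_{a+nt,\,b+n(t+s)}=X_{ab}(s)-tk\,\delta_{a,b}\delta_{s,0}\qquad(s,t\in\Z).
\]
The raising generators are $X_{ab}$ with $a<b$. A module is \emph{admissible} if it has a $\Z_{\geq0}$-grading in which $X(s)$ has degree $-s$.

Given operators $E_{ij}$ and $P_i$, consider
\begin{align}\label{gens}
x^+_{i,0}=E_{i,i+1},\qquad x^-_{i,0}=E_{i+1,i},\qquad T_i=P_i-P_{i+1}-\tfrac12(E_{ii}-E_{i+1,i+1}).
\end{align}
The following is the evaluation map of \cite{G}, in the form proved in \cite{K1} (with the correction), written in our normalization.

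\begin{thm}\label{ev}
Let $p\geq3$, let $E_{ij}$ be the generators of $\glh_p(k)$ acting on an admissible module, and let $P_i=\sum_{j<i}E_{ij}E_{ji}+\frac12E_{ii}(E_{ii}+1)$. Then \eqref{gens} defines a $\Y_p(k)$-module structure.
\end{thm}

\subsection{Free fermions}
Let $\psi_{a,i},\psi^*_{a,i}$, $a\in\Z$, $1\leq i\leq p$, be fermions with $\{\psi_{a,i},\psi^*_{b,j}\}=\delta_{a,b}\delta_{i,j}$. Let $\F$ be the Fock space generated by a vector annihilated by $\psi^*_{a,i}$, $a\leq0$, and $\psi_{a,i}$, $a>0$. We call $i$ the flavor, and extend it to all integers by
\[
\psi_{a,i+p}=\psi_{a+r,i},\qquad\psi^*_{a,i+p}=\psi^*_{a+r,i}.
\]
For all $i,j\in \Z$, let $\no{\psi^*_{a,i}\psi_{b,j}}$ be $\psi^*_{a,i}\psi_{b,j}-1$ if $i=j$, $a=b\leq0$, and $\psi^*_{a,i}\psi_{b,j}$ otherwise. Define
\begin{align*}
E_{ij}=\sum_{a\in\Z}\no{\psi^*_{a,i}\psi_{a,j}},\qquad e^i_{ab}=\sum_{t\in\Z}\no{\psi^*_{a+rt,i}\psi_{b+rt,i}},\qquad D_i=\sum_{a\in\Z}\lceil a/r\rceil\no{\psi^*_{a,i}\psi_{a,i}},
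\end{align*}
and $n_i=E_{ii}$. The $E_{ij}$ are $\gl_p$ currents with the cocycle $r\tr XX'$. For each $i$, the $e^i_{ab}$ are $\gl_r$ currents with the cocycle $\tr XX'$.

Let $V$ be an admissible $\glh_r(\kappa)$-module, with the generators denoted by $J_{ab}$. On $V\otimes\F$, set
\begin{align}\label{P}
P_i=\sum_{j<i}E_{ij}E_{ji}+\tfrac12n_i(n_i+1)-\Omega_i+\kappa D_i,\qquad \Omega_i=\sum_{a=1}^r\sum_{b\in\Z}J_{ab}\,e^i_{ba}.
\end{align}
We call the sum of the degree in $V$ and $D_1+\dots+D_p$ the \emph{energy}. It is non-negative, and the $P_i$ preserve it.

Let $\tau=\kappa+r$. We have $n_{i+p}=n_i-r$, $D_{i+p}=D_i-n_i$, and $\Omega_{i+p}=\Omega_i-\tr J(0)$. Hence
\begin{align}\label{Pper}
P_{i+p}=P_i-\tau n_i+\tr J(0)+r(r-1)/2,
\end{align}
and the operators defined by \eqref{gens}, \eqref{higher} have the periodicity required in a $\Y_p(\tau)$-module. We say that the pair $(V,p)$ is \emph{good} if \eqref{gens}, \eqref{P} define a $\Y_p(\kappa+r)$-module structure on $V\otimes\F$.

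Let $M_\lambda$ be the Verma module over $\glh_r(\kappa)$ generated by $\ket\lambda$, where $J_{aa}\ket\lambda=\lambda_a\ket\lambda$, $1\leq a\leq r$.

\begin{thm}\label{T1}
The pair $(M_\lambda,p)$ is good for all $\lambda\in\C^r$, $\kappa\in\C$, and $p\geq2$.
\end{thm}

The proof is given in the next section. It starts from the following case. Let $\B$ be the Fock space of a boson, $[\beta_s,\beta_{s'}]=s\delta_{s+s',0}$, with $\beta_0$ acting by an arbitrary scalar. It is a $\glh_r(0)$-module with $J_{ab}(s)=-\delta_{a,b}\beta_s$.

\begin{lem}\label{base}
The pair $(\B,p)$ is good for $p\geq3$.
\end{lem}
\begin{proof}
Add $\beta_s$ to $E_{i,i+ps}$ for all $i,s$, and leave the other $E_{ij}$ unchanged. The resulting operators define an action of $\glh_p(r)$ on $\B\otimes\F$. The operator $P_i$ of Theorem \ref{ev} acquires the term $\sum_{s\in\Z}\beta_{-s}E_{i,i+ps}=-\Omega_i$, and terms which do not depend on $i$.
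\end{proof}

\section{Fused currents}\label{secF}
In this section, we prove Theorem \ref{T1} by removing nodes one at a time.

\subsection{Removing a node}
Let $\chi_a,\chi^*_a$, $a\in\Z$, be one more flavor of fermions, with the Fock space $\F_\chi$ and the operators $e^\chi_{ab},n_\chi,D_\chi$. If $V$ is an admissible $\glh_r(\kappa-1)$-module, then $V'=V\otimes\F_\chi$ is an admissible $\glh_r(\kappa)$-module.

The space $V'\otimes\F$ carries the operators of the pair $(V',p)$. For each integer $t>0$, it also carries the operators of the pair $(V,p+1)$. We mark the latter with a tilde and define them by
\[
\tilde\psi_{a,0}=\chi_{a+rt},\qquad\tilde\psi_{a,i}=\psi_{a,i}\quad(1\leq i\leq p).
\]
Here $\tilde\tau=\tau-1$. The energy always refers to the pair $(V',p)$. All the $\tilde P_i$ preserve it. We call a vector \emph{low} if its energy is less than $t$.

\begin{lem}\label{low}
On low vectors, $\tilde T_i=T_i+t\,(n_i-n_{i+1})$ for $1\leq i\leq p-1$.
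\end{lem}
\begin{proof}
Let $1\leq i\leq p$, $B_s=\sum_a\psi^*_{a,i}\chi_{a+rs}$, and $B_s^*=\sum_a\chi^*_{a+rs}\psi_{a,i}$. Then
\[
\sum_{j<i}\tilde E_{ij}\tilde E_{ji}=\sum_{j<i}E_{ij}E_{ji}+\sum_{s\leq t}B_sB_s^*.
\]
We have $[B_s,B_s^*]=n_i-n_\chi+rs$, and $B_s$ lowers the energy by $s$. Thus, on low vectors,
\[
\sum_{s\leq t}B_sB^*_s=\sum_{s\leq0}B_sB_s^*+\sum_{s>0}B_s^*B_s+t(n_i-n_\chi)+rt(t+1)/2.
\]
By Lemma \ref{wick}, the first two sums give $-\sum e^\chi_{ab}e^i_{ba}+D_i+D_\chi-n_\chi$. Comparing with \eqref{P}, we see that $\tilde P_i-P_i-tn_i$ does not depend on $i$.
\end{proof}

\begin{prop}\label{fusion}
If $(V,p+1)$ is good, then $(V',p)$ is good.
\end{prop}
\begin{proof}
We check each relation on a given vector, so we can take $t$ large enough that this vector and those of nearby energy are low.

For $1\leq i\leq p-1$, the operators $\tilde x^\pm_{i,0}=x^\pm_{i,0}$ preserve the energy. By Lemma \ref{low} and \eqref{higher}, on low vectors
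\begin{align}\label{shift}
\tilde x_i^\pm[f(z)]=x_i^\pm[f(z+t)],\qquad\tilde h_i(u)=h_i(u-t).
\end{align}
For $1\leq i,j\leq p-1$, we have $\tilde\varphi_{ij}=\varphi_{ij}$. Hence all relations involving only the nodes $1,\dots,p-1$ hold, including $T_i=h_{i,1}-\frac12h_{i,0}^2$. Our formulas are invariant under $i\mapsto i+1$, so the same is true for any $p-1$ consecutive nodes. Each relation involves at most two nodes modulo $p$. This settles the case $p\geq3$.

Let $p=2$. By the same invariance, it remains to check \eqref{Y1} between the nodes $1$ and $2$, and \eqref{Y2} for $i=1$, $j=2$. Introduce the fused currents
\[
\mathsf X^+[f]=\tilde x_2^+[f]\,\tilde x^+_{3,0},\qquad\mathsf X^-[f]=\tilde x^-_{3,0}\,\tilde x_2^-[f].
\]
The operators $\tilde x_2^+[f]$ and $\tilde x_3^-[g]$ lower the energy by $t+1$ and $t$, so they annihilate low vectors. Since $x^+_{2,0}=[\tilde x^+_{2,0},\tilde x^+_{3,0}]$ and $x^-_{2,0}=[\tilde x^-_{3,0},\tilde x^-_{2,0}]$, we get $\mathsf X^\pm[1]=x^\pm_{2,0}$ on low vectors. For the same reason, one side of \eqref{Y3} vanishes on low vectors, and therefore
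\[
\tilde x_2^+[f]\,\tilde x_3^+[g]=\mathsf X^+[f(z)g(z+1)],\qquad\tilde x_3^-[g]\,\tilde x_2^-[f]=\mathsf X^-[f(z)g(z+1)].
\]
We have $\tilde\varphi_{12}(u-z)\,\tilde\varphi_{13}(u-z-1)=\phi_1(u-z)\,\phi_{-1}(u-z-\tau)=\varphi_{12}(u-z)$. Thus, on low vectors,
\begin{align}\label{fusedrel}
\tilde h_1(u)\,\mathsf X^\pm[f]\,\tilde h_1(u)^{-1}=\mathsf X^\pm[\varphi_{12}(u-z)^{\pm1}f],\qquad[\tilde x_1^\mp[g],\mathsf X^\pm[f]]=0.
\end{align}
In particular, $[\tilde T_1,\mathsf X^\pm[f]]=\mp\mathsf X^\pm[(2z+\tau)f]$. By Lemma \ref{low},
\[
[T_1,\mathsf X^\pm[f]]=\mp\mathsf X^\pm[(2z-2t+\tau)f].
\]
By \eqref{Pper}, the operator $T_1+T_2-\tau n_1$ is central, and $[n_1,\mathsf X^\pm[f]]=\mp\mathsf X^\pm[f]$. It follows that $[T_2,\mathsf X^\pm[f]]=\pm2\mathsf X^\pm[(z-t)f]$. Hence $\mathsf X^\pm[f(z)]=x_2^\pm[f(z+t)]$, and \eqref{shift}, \eqref{fusedrel} give the remaining relations.
\end{proof}

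\subsection{Proof of Theorem \ref{T1}}
By Lemma \ref{base} and Proposition \ref{fusion}, the pair $(\B\otimes\F_\chi^{\otimes N},p)$ is good for all $N\geq1$, $p\geq2$. Here $\kappa=N$.

Suppose that the numbers
\begin{align}\label{gaps}
\lambda_1-\lambda_2,\ \dots,\ \lambda_{r-1}-\lambda_r,\ N-\lambda_1+\lambda_r
\end{align}
are non-negative integers. For a suitable value of $\beta_0$, a product of highest weight vectors of the factors has weight $\lambda$. This gives a homomorphism $M_\lambda\to\B\otimes\F_\chi^{\otimes N}$. It is injective on any given finite set of weight spaces $M_\lambda[\lambda-\alpha]$ once the numbers \eqref{gaps} are large, since the map to the irreducible quotient has this property.

Apply a relation to a vector of the standard basis of $M_\lambda\otimes\F$. The result is a finite combination of basis vectors, with coefficients polynomial in $(\lambda,\kappa)$. These polynomials vanish whenever $\kappa=N$ and the numbers \eqref{gaps} are large integers. Such points are Zariski dense. \qed

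\section{The coset and its modules}\label{secC}
In this section, we restrict the Yangian action to singular vectors. From now on the parameters are \emph{generic}, meaning that
\[
\kappa\notin\Q,\qquad\lambda_a-\lambda_b\notin\Q+\Q\kappa\quad(a\neq b).
\]

\subsection{The coset}
Let $V^\kappa$ be the vacuum vertex algebra of $\glh_r(\kappa)$. We regard $\F$ as the vertex superalgebra generated by fermions of conformal weight $1/2$. Let $L^i$ be the conformal vector of the flavor $i$, so that $L^i_0=D_i-\frac12n_i$. The currents
\[
\mathbf J_{ab}=J_{ab}+e_{ab},\qquad e_{ab}=\sum_{i=1}^pe^i_{ab},
\]
generate $\glh_r(\kappa+p)$. Let $\Co\subset V^\kappa\otimes\F$ be their commutant.

\begin{lem}\label{incoset}
The operators $x^\pm_{i,m},h_{i,m}$ on $M_\lambda\otimes\F$ are locally finite sums of products of modes of $\Co$. In particular, they commute with the $\mathbf J_{ab}$.
\end{lem}
\begin{proof}
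Let $\bar J=\tau^{-1}\tr J$. Set $\hat E_{i,i+ps}=E_{i,i+ps}-\bar J(s)$, and $\hat E_{ij}=E_{ij}$ if $i\not\equiv j$. These operators commute with the $\mathbf J_{ab}$, and they are modes of currents of $\Co$, up to constants. This covers $x^\pm_{i,0}$.

For $1\leq i\leq p$, consider the following vector of weight two in $V^\kappa\otimes\F$:
\[
U_i=\kappa L^i-\sum_{a,b=1}^rJ_{ab}(-1)e^i_{ba}(-1)\mathbf 1+\bar J(-1)\tr e^i(-1)\mathbf 1.
\]
It is annihilated by $\mathbf J_{ab}(s)$ for $s=0$ and $s\geq2$. The vector $\mathbf J_{ab}(1)U_i=(\delta_{a,b}\bar J(-1)-J_{ab}(-1))\mathbf 1$ does not depend on $i$. Hence $U_i-U_j\in\Co$.

By \eqref{P}, the operator $P_i$ is the sum of the zero mode of $U_i$, of $\sum_{j<i}\hat E_{ij}\hat E_{ji}$, of a polynomial in $\hat E_{ii}$, and of a term independent of $i$. Together with \eqref{Pper}, this proves the claim for $T_i$. The rest follows from \eqref{higher}.
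\end{proof}

\subsection{Multiplicity spaces}
Fix integers $p>\nu_1\geq\dots\geq\nu_r\geq0$. Let $N\subset M_\lambda\otimes\F$ be the space of vectors which are annihilated by the raising generators $\mathbf J_{ab}$ and satisfy $\mathbf J_{aa}=\lambda_a+\nu_a$, $1\leq a\leq r$. It is a $\Co$-module. By Theorem \ref{T1} and Lemma \ref{incoset}, it is also a $\Y_p(\tau)$-module.

Let $\F_\nu\subset\F$ be the subspace where $e_{aa}=\nu_a$, $1\leq a\leq r$. For each such $a$, the fermions $\psi_{a,i}$, $i\in\Z$, form a semi-infinite wedge space, and we take its part of charge $\nu_a$. Thus $\F_\nu$ has a basis labeled by $r$-tuples of partitions. Adding a box moves a particle from some position $i$ to $i+1$, and we say that the box has color $i\bmod p$. Counting the boxes of each color gives a grading by $\bv=(v_i)\in\Z^{\Z/p\Z}$. We write $\alpha_i$ for the unit vectors. In degree $\bv$, the operator $n_i-n_{i+1}$ acts by
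\[
\mu_i(\bv)=w_i-2v_i+v_{i-1}+v_{i+1},\qquad w_i=\#\{a:\nu_a\equiv i\bmod p\}.
\]

For $y\in N$, let $\lt(y)\in\F_\nu$ be the coefficient of $\ket\lambda$ in $y$. The module $M_\lambda$ is irreducible, hence coinduced from the Borel subalgebra. By Frobenius reciprocity, the map $\lt:N\to\F_\nu$ is bijective. It preserves the $n_i$ and the energy, which together determine $\bv$. We obtain a grading $N=\bigoplus N_\bv$ in which $x^\mp_{i,m}$ has degree $\pm\alpha_i$.

Let $\ket{\mathbf 0}\in\F_\nu$ be the vector of the empty partitions. In this vector, the flavor $i$, $0\leq i\leq p$, is filled exactly at the positions $a\leq n_i$, where $n_i=\#\{b:\nu_b\geq i\}$. Hence $\omega=\ket\lambda\otimes\ket{\mathbf 0}$ is singular, and it spans $N_{\mathbf 0}$.

\begin{prop}\label{hw}
Let $z_a=a+\kappa-\lambda_a$. For $0\leq i\leq p-1$, we have $x^+_{i,m}\omega=0$ and
\[
h_i(u)\,\omega=\prod_{a:\,\nu_a=i}\frac{u-z_a+1}{u-z_a}\;\omega.
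\]
\end{prop}
\begin{proof}
The first claim follows from the grading. The space $\lt(N_{\alpha_i})$ has the basis $y_a=\psi^*_{a,i+1}\psi_{a,i}\ket{\mathbf 0}$, where $\nu_a=i$. We have $x^-_{i,0}\ket{\mathbf 0}=\sum_ay_a$ and $x^+_{i,0}y_a=\ket{\mathbf 0}$. By Lemma \ref{first}, the operator $T_i$ acts on $N_{\alpha_i}$ as its eigenvalue on $\omega$ minus $2Z$, where
\begin{align}\label{Z}
Zy_a=z_ay_a+\sum_{b<a}y_b.
\end{align}
Let $\xi$ be the column with all entries equal to $1$. Then $h_{i,m}\omega=x^+_{i,0}x^-_{i,m}\omega=(\xi^tZ^m\xi)\,\omega$. So the eigenvalue of $h_i(u)$ is
\[
1+\xi^t(u-Z)^{-1}\xi=\frac{\det(u-Z+\xi\xi^t)}{\det(u-Z)}.
\]
The matrices $Z$ and $Z-\xi\xi^t$ are triangular, with the diagonal entries $z_a$ and $z_a-1$.
\end{proof}

Let $(\ ,\ )$ be the symmetric bilinear form on $M_\lambda\otimes\F$ such that $(\omega,\omega)=1$, $J_{ab}$ is adjoint to $J_{ba}$, and $\psi_{a,i}$ is adjoint to $\psi^*_{a,i}$. The $P_i$ are self-adjoint, so $x^+_{i,m}$ is adjoint to $x^-_{i,m}$.

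\section{Instantons on \texorpdfstring{$\C^2/\Z_p$}{C2/Zp}}\label{secI}
In this section, we identify $N$ with the equivariant cohomology and compute the partition function.

\subsection{Quiver varieties}
Let a primitive $p$-th root of unity $\zeta$ act on $\C^2$ with the eigenvalues $\zeta,\zeta^{-1}$, and on the framing $\C^r$ with the eigenvalues $\zeta^{\nu_a}$. The components of the fixed locus in the moduli space of framed torsion free sheaves of rank $r$ on $\mathbb P^2$ are the Nakajima varieties $\M(\bv)$ of the cyclic quiver with the framing $(w_i)$. Every framing occurs for some $\nu$. Write $\dim\M(\bv)=2d(\bv)$. Then $d(\bv+\alpha_i)=d(\bv)+\mu_i(\bv)-1$.

Let $\ve_1,\ve_2,u_1,\dots,u_r$ be the equivariant parameters. All formulas are homogeneous, so we assume $\ve_1+\ve_2=1$. We relate the parameters by
\begin{align}\label{param}
\ve_1=\frac{\kappa+r+p}{p},\qquad\ve_2=-\frac{\kappa+r}{p},\qquad u_a=a+\kappa-\lambda_a-\nu_a\ve_2.
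\end{align}
Let $H=\bigoplus H_\bv$ be the localized equivariant cohomology of the $\M(\bv)$ at these values.

We recall the standard description of $H$, see \cite{N2}, \cite{V}, \cite{Ne}. The torus fixed points are $r$-tuples of partitions $\pi$. Their classes $b_\pi$ form a basis of $H$, and $\int b_\pi=1$. The box in column $k\geq0$ and row $l\geq0$ of the $a$-th partition has color $\nu_a+k-l$ and weight $x=u_a+k\ve_1+l\ve_2$. Different boxes have different weights. Let $t_1=e^{\ve_1}$, $t_2=e^{\ve_2}$, $\mathsf W=\sum_a e^{u_a}$, and $\mathsf V=\sum_{\square\in\pi}e^{x}$. The tangent character $\mathsf T_\pi$ is the color zero part of
\[
\mathsf W\mathsf V^*+t_1t_2\mathsf V\mathsf W^*-(1-t_1)(1-t_2)\mathsf V\mathsf V^*.
\]
The tautological complex $\mathsf C_i$ has the character given by the color $i$ part of $\mathsf W-(1-t_1)(1-t_2)\mathsf V$. It equals $\sum_{\rm add}e^x-\sum_{\rm rem}e^{x+1}$, where the sums are over the addable and the removable boxes of color $i$. Its rank is $\mu_i(\bv)$. The Hecke correspondence of color $i$ has the tangent character $\mathsf T'=\mathsf T_\pi+e^{-x}\mathsf C_i(\pi)-1$ at the point $(\pi,\pi+\square)$.

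For $i\in\Z$ and a box of color $i$, write $z=x+i\ve_2$. Set
\[
Y_i(u;\pi)=\frac{\prod_{\rm rem}(u-z-1)}{\prod_{\rm add}(u-z)}.
\]
The formulas above give the ratios of Euler classes
\begin{align}\label{euler}
\frac{\eu(\mathsf T_\pi)}{\eu(\mathsf T')}=(-1)^{\mu_i(\bv)-1}\Res_{u=z}Y_i(u;\pi),\qquad\frac{\eu(\mathsf T_{\pi+\square})}{\eu(\mathsf T')}=\Res_{u=z}\frac1{Y_i(u+1;\pi+\square)},
\end{align}
where $\pi$ has degree $\bv$. Thus, up to signs depending only on $i$ and $\bv$, the Hecke operators of \cite{N1} and \cite{V} are
\begin{align}
x^-_{i,m}b_\pi&=(-1)^{v_{i-1}}\sum_{\square\ {\rm add}}z^m\Res_{u=z}Y_i(u;\pi)\;b_{\pi+\square},\label{gm}\\
x^+_{i,m}b_\pi&=(-1)^{v_{i-1}}\sum_{\square\ {\rm rem}}z^m\Res_{u=z}Y_i(u+1;\pi)^{-1}\;b_{\pi-\square},\label{gp}\\
h_i(u)b_\pi&=\frac{Y_i(u;\pi)}{Y_i(u+1;\pi)}\;b_\pi.\label{gh}
\end{align}
In particular, $T_i$ is the multiplication by $c_1(\mathsf C_i)+(i\ve_2-\frac12)\mu_i(\bv)$. These operators satisfy \eqref{Y1}, \eqref{Y2} and act irreducibly. We verify this, with our signs, in Lemma \ref{geom}.

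\subsection{The action of the coset}

\begin{thm}\label{T2}
There is a unique isomorphism $N\to H$ which sends $\omega$ to $b_\emptyset$ and commutes with all $x^\pm_{i,m},h_{i,m}$. It maps $N_\bv$ onto $H_\bv$, and
\begin{align}\label{form}
(y,y')=(-1)^{d(\bv)}\int_{\M(\bv)}y\,y'\qquad(y,y'\in N_\bv).
\end{align}
Thus $\Co$, and hence the algebra \eqref{Arp}, acts on $H$. The $\Co$-module $H$ is irreducible, and $(\slh_p)_r$ acts by the Nakajima operators.
\end{thm}
\begin{proof}
By \eqref{param}, the first box of the $a$-th partition has $z=z_a$ for $i=\nu_a$. By Proposition \ref{hw} and \eqref{gh}, the vectors $\omega$ and $b_\emptyset$ have the same eigenvalues of all $h_i(u)$.

Let $X^-$ and $X^+$ be monomials in the $x^-_{i,m}$ and in the $x^+_{i,m}$ of opposite degrees. The scalar by which $X^+X^-$ acts on $\omega$ is computed from these eigenvalues using only \eqref{Y1}, \eqref{Y2}. So $X^+X^-$ acts on $b_\emptyset$ by the same scalar. Since $H$ is irreducible, the assignment $X^-\omega\mapsto X^-b_\emptyset$ is a well-defined surjection from the span of the vectors $X^-\omega$ onto $H$. By the same relations, it commutes with all the operators. Both $N_\bv$ and $H_\bv$ have bases labeled by the tuples of partitions of degree $\bv$. Hence this span is $N$, and the map is bijective.

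We have $\int b_\pi b_{\pi'}=\delta_{\pi,\pi'}\eu(\mathsf T_\pi)$. By \eqref{euler}, the operators $x^+_{i,m}$ and $x^-_{i,m}$ are adjoint with respect to the right hand side of \eqref{form}. This property and the value on $\omega$ determine the form.

Finally, by Lemma \ref{incoset}, a $\Co$-submodule of $N$ is preserved by all $x^\pm_{i,m},h_{i,m}$, so it is $0$ or $N$.
\end{proof}

From now on we identify $N$ with $H$.

\subsection{The Whittaker vector}
Let $\Wh$ be the vector in the completion of $M_\lambda$ such that
\[
(\Wh,\ket\lambda)=1,\qquad J_{a,a+1}\Wh=-\Wh,\qquad J_{ab}\Wh=0\quad(b>a+1).
\]

A \emph{ground state} of $\F$ is a vector in which each flavor $i$ is filled exactly at the positions $a\leq n_i$. On the span of the ground states, let $S_i$ act by $\psi^*_{n_i+1,i}$. Then $S_i^{-1}$ acts by $\psi_{n_i,i}$, we have $S_{i+p}=S_i$, and $S_i$ anticommutes with $S_j$ for $i\not\equiv j$. Starting from $\ket{\mathbf 0}$, define the ground states $\ket\bv$ by
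\begin{align}\label{ground}
\ket{\bv+\alpha_i}=(-1)^{v_{i-1}}S_{i+1}S_i^{-1}\ket\bv.
\end{align}
This is consistent. Indeed, for $i\not\equiv j$, exchanging $S_{i+1}S_i^{-1}$ and $S_{j+1}S_j^{-1}$ gives one factor $-1$ for each of the congruences $i+1\equiv j$ and $j+1\equiv i$, and the signs in \eqref{ground} give the same factors.

Let $g_\bv\in N_\bv$ be the orthogonal projection of $\Wh\otimes\ket\bv$. In other words, $(g_\bv,y)=(\Wh\otimes\ket\bv,y)$ for $y\in N_\bv$.

We say that a linear functional $G$ on $N$ is a \emph{Whittaker functional} if, for all $i$, $\bv$, and $y\in N_\bv$, with $\mu=\mu_i(\bv)$,
\begin{align}
G(x^-_{i,m}y)&=(-1)^{v_{i-1}}\delta_{m,\mu-1}\,G(y)&&(0\leq m\leq\mu-1),\label{Wm}\\
G(x^+_{i,m}y)&=(-1)^{v_{i-1}}\delta_{m,-\mu-1}\,G(y)&&(0\leq m\leq-\mu-1).\label{Wp}
\end{align}

\begin{thm}\label{T3}
There is a unique Whittaker functional with $G(\omega)=1$. On $N_\bv$ it is given both by $(g_\bv,\,\cdot\,)$ and by $\int_{\M(\bv)}$. Consequently, $g_\bv=(-1)^{d(\bv)}[\M(\bv)]$, and the coefficients of the Nekrasov partition function are
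\[
\int_{\M(\bv)}1=\sum_\pi\frac1{\eu(\mathsf T_\pi)}=(-1)^{d(\bv)}(g_\bv,g_\bv).
\]
\end{thm}
\begin{proof}
We first prove uniqueness. Let $G$ be a Whittaker functional with $G(\omega)=0$. Let $\bv\neq\mathbf 0$, and assume that $G$ vanishes on all $N_{\bv-\alpha_i}$. If $\mu_i(\bv)\leq-1$ for some $i$, then $G$ vanishes on $N_\bv$ by \eqref{Wp}. Suppose that all $\mu_i(\bv)\geq0$. Take $\pi$ of degree $\bv$, and a color $i$ for which $\pi$ has $k\geq1$ removable boxes. The set of addable and removable boxes of color $i$ has $n=2k+\mu_i(\bv)$ elements. They can be added and removed independently, and $\pi$ corresponds to a $k$-element subset. By \eqref{Wm}, $G$ vanishes on $x^-_{i,m}N_{\bv-\alpha_i}$ for $m\leq n-2k+1$. By \eqref{gm} and Lemma \ref{cube}, $G(b_\pi)=0$.

Next, consider the integral. The sums of the coefficients in \eqref{gm} and \eqref{gp} are $(-1)^{v_{i-1}}$ times the coefficients of $u^{-1}$ in $u^mY_i(u;\pi)$ and $u^mY_i(u+1;\pi)^{-1}$. Since $Y_i(u;\pi)=u^{-\mu}(1+O(u^{-1}))$, the integral is a Whittaker functional.

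It remains to prove \eqref{Wm}, \eqref{Wp} for $G(y)=(\Wh\otimes\ket\bv,y)$. Introduce the principal degree by
\[
\deg J_{ab}=a-b,\qquad\deg\psi^*_{a,j}=-\deg\psi_{a,j}=a\quad(i\leq j<i+p).
\]
The operators $T_i$ and $x^\pm_{i,0}$ have degree zero. Among the vectors of $\F$ with given charges $n_j$, the ground state is the unique vector of minimal degree, up to a scalar. We have $\deg\ket\bv-\deg\ket{\bv+\alpha_i}=\mu-1$.

Let $X$ be a product of $k$ generators $J_{ab}$, of total degree $l\geq k$. We claim that, for $y'\in M_\lambda$, the pairing $(\Wh,Xy')$ equals $(-1)^k(\Wh,y')$ if all the factors have degree one, and is zero otherwise. The first case is the definition of $\Wh$. In the second case, some factor has degree at least two. We move it to the left, where it gives zero. The commutators are shorter products of the same degree, and they give zero by induction on $k$.

By \eqref{higher} and \eqref{P}, $x^-_{i,m}$ is a sum of terms $X\otimes X'$. Here $X$ is a product of $k\leq m$ generators, of some total degree $l$, and $X'$ is an operator on $\F$ of degree $-l$. Apply such a term to $y'\otimes y''$, where $y''$ is homogeneous and has the same charges as $\ket\bv$. The pairing with $\Wh\otimes\ket{\bv+\alpha_i}$ vanishes unless
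\[
l=\deg y''-\deg\ket{\bv+\alpha_i}\geq\mu-1.
\]
Let $m\leq\mu-1$. By the claim, a term contributes only if $k=l=m=\mu-1$, all the factors of $X$ have degree one, and $y''$ is proportional to $\ket\bv$. This proves \eqref{Wm} for $m<\mu-1$. For $m=\mu-1$, it shows that we may replace $T_i$ with $\Lambda_i-\Lambda_{i+1}$, where $\Lambda_j=\sum_a\psi^*_{a,j}\psi_{a+1,j}$. We have
\[
\bigl(-\tfrac12\ad(\Lambda_i-\Lambda_{i+1})\bigr)^mE_{i+1,i}=\sum_a\psi^*_{a,i+1}\psi_{a+m,i}.
\]
Since $m=n_i-n_{i+1}-1$, only the summand $a=n_{i+1}+1$ connects $\ket\bv$ with $\ket{\bv+\alpha_i}$. It acts as $S_{i+1}S_i^{-1}$, and \eqref{Wm} follows from \eqref{ground}.

The proof of \eqref{Wp} is the same. It uses $\deg\ket\bv-\deg\ket{\bv-\alpha_i}=-\mu-1$ and
\[
\bigl(\tfrac12\ad(\Lambda_i-\Lambda_{i+1})\bigr)^mE_{i,i+1}=\sum_a\psi^*_{a,i}\psi_{a+m,i+1},
\]
where the relevant summand acts as $S_iS_{i+1}^{-1}$.

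The last two statements of the theorem now follow from \eqref{form}.
\end{proof}

Note that if all $\mu_i(\bv)\geq0$, then by \eqref{Wm} the vector $g_\bv$ is a highest weight vector for $(\slh_p)_r$.

For example, let $r=p=2$, $\nu=(1,1)$, $\bv=\alpha_1$, and $\ell=\lambda_1-\lambda_2$. Then $\M(\bv)=T^*\mathbb P^1$, and the integral of $1$ is $2/(1-(u_1-u_2)^2)=-2/(\ell(\ell+2))$. On the other side, $g_\bv$ lies in the product of $M_\lambda$ and the three-dimensional $\mathfrak{sl}_2$-module, and a direct computation gives $(g_\bv,g_\bv)=2/(\ell(\ell+2))$.

\appendix

\section{}\label{appA}
This Appendix contains the computations used in Lemma \ref{low} and Proposition \ref{hw}.

\begin{lem}\label{wick}
With $B_s,B_s^*$ as in Lemma \ref{low},
\[
\sum_{s\leq0}B_sB_s^*+\sum_{s>0}B_s^*B_s=-\sum_{a=1}^r\sum_{b\in\Z}e^\chi_{ab}e^i_{ba}+D_i+D_\chi-n_\chi.
\]
\end{lem}
\begin{proof}
We use the Wick theorem. The normal ordered quartic terms give the first term on the right. The double contractions vanish, because they require $a\leq0<a+rs$ with $s\leq0$, or $a+rs\leq0<a$ with $s>0$. In the single contractions, the coefficients of $\no{\psi^*_{a,i}\psi_{a,i}}$ and $\no{\chi^*_a\chi_a}$ are, respectively,
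\begin{align*}
\#\{s\leq0:a+rs>0\}-\#\{s>0:a+rs\leq0\}&=\lceil a/r\rceil,\\
\#\{s>0:a-rs>0\}-\#\{s\leq0:a-rs\leq0\}&=\lceil a/r\rceil-1.\qedhere
\end{align*}
\end{proof}

\begin{lem}\label{first}
Let $0\leq i\leq p-1$, and identify $N_{\alpha_i}$ with its image under $\lt$. The operators $P_i$, $P_{i+1}$, $T_i$ act on this space as their eigenvalues on $\omega$ plus $-Z$, $Z+1$, $-2Z$, respectively, where $Z$ is given by \eqref{Z}.
\end{lem}
\begin{proof}
In this proof, $n_i,n_{i+1}$ denote the charges of $\ket{\mathbf 0}$. The indices of the $y_a$ run over $n_{i+1}<a\leq n_i$. For $y\in N$ and $b<c$, we have $J_{bc}y=-e_{bc}y$. Hence
\[
\lt(-\Omega_jy)=\Bigl(-\sum_{a=1}^r\lambda_ae^j_{aa}+\sum_{b<c}e^j_{cb}e_{bc}\Bigr)\lt(y),
\]
where the pairs $(b,c)$ are taken modulo $(r,r)$. The vector $e_{bc}y_a$ vanishes unless we can choose $n_{i+1}<b<c\leq n_i$. In that case,
\[
e_{bc}y_a=(\delta_{a,c}-\delta_{a,b})y_{bc},\qquad y_{bc}=\psi^*_{b,i+1}\psi_{c,i}\ket{\mathbf 0},\qquad e^i_{cb}y_{bc}=-y_b,\qquad e^{i+1}_{cb}y_{bc}=y_c.
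\]
The table lists the action of each part of $P_j$ on $y_a$, after subtracting its eigenvalue on $\ket{\mathbf 0}$.
\[
\begin{array}{c|c|c}
&j=i&j=i+1\\\hline
\sum_{k<j}E_{jk}E_{kj}&0&\sum_by_b\\
\frac12E_{jj}(E_{jj}+1)&-n_iy_a&(n_{i+1}+1)y_a\\
\kappa D_j-\sum_b\lambda_be^j_{bb}&(\lambda_a-\kappa)y_a&(\kappa-\lambda_a)y_a\\
\sum_{b<c} e^j_{cb}e_{bc}&(n_i-a)y_a-\sum_{b<a}y_b&(a-1-n_{i+1})y_a-\sum_{b>a}y_b
\end{array}
\]
The two columns add up to $-Zy_a$ and $(Z+1)y_a$. The term $-\frac12(E_{ii}-E_{i+1,i+1})$ of $T_i$ contributes $1$.
\end{proof}

\section{}\label{appB}
This Appendix contains the computations with fixed points used in Section \ref{secI}.

\begin{lem}\label{geom}
The operators \eqref{gm}--\eqref{gh} satisfy \eqref{Y1}, \eqref{Y2}, and $H$ is irreducible.
\end{lem}
\begin{proof}
Adding a box of color $i$ multiplies $Y_i$ by $(u-z)(u-z-1)$, divides $Y_{i+1}$ by $u-z-1$, and divides $Y_{i-1}$ by $u-z$. For $p=2$, the last two rules both apply, via $Y_{i+1}(u)=Y_{i-1}(u+\tau)$. This gives \eqref{Y2}.

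By the first rule, an addable box contributes $\Res_{u=z}u^{m+l}h_i(u)$ to the diagonal entry of $x^+_{i,m}x^-_{i,l}$. A removable box contributes $-\Res_{u=z}u^{m+l}h_i(u)$ to the diagonal entry of $x^-_{i,l}x^+_{i,m}$. These are all the poles of $h_i(u)$, so the diagonal part of the commutator is $h_{i,m+l}$.

Consider an entry which adds a box of color $i$ and weight $x$, and removes another box of color $j$ and weight $x'$. Omit the signs in \eqref{gm}, \eqref{gp} and the common factor given by the two residues at $\pi$. Then $x_j^+x_i^-$ and $x_i^-x_j^+$ give, respectively,
\begin{align*}
&\frac1{(x'-x)(x'-x+1)}&&\text{and}&&\frac1{(x-x')(x-x'-1)}&&(j\equiv i),\\
&x'-x+\ve_2&&\text{and}&&x-x'-\ve_2&&(j\equiv i+1),\\
&x'-x+\ve_1&&\text{and}&&x-x'-\ve_1&&(j\equiv i-1).
\end{align*}
For $p=2$ the last two lines are multiplied, and for other $j$ both factors are $1$. Thus the two orders differ by one factor $-1$ for each of the congruences $j\equiv i\pm1$. The omitted signs give the same factors, and \eqref{Y1} follows.

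An addable box and a removable box of one partition never lie on the same diagonal. Hence all residues in \eqref{gm}, \eqref{gp} are nonzero, and the poles of the $h_i(u)$ determine $\pi$. So a submodule is spanned by some of the $b_\pi$, and it is closed under adding and removing boxes.
\end{proof}

Let $z_1,\dots,z_n\in\C$ satisfy $z_s-z_{s'}\notin\{0,\pm1\}$ for $s\neq s'$. For $S\subset\{1,\dots,n\}$, let $Y_S(u)=\prod_{s\in S}(u-z_s-1)/\prod_{s\notin S}(u-z_s)$.

\begin{lem}\label{cube}
Let $k\geq1$ and $n\geq2k-1$. Let $\gamma$ be a function on the $k$-element subsets such that
\[
\sum_{s\notin S}z_s^m\,\gamma(S\cup\{s\})\Res_{u=z_s}Y_S(u)=0\qquad(|S|=k-1,\ 0\leq m\leq n-2k+1).
\]
Then $\gamma=0$.
\end{lem}
\begin{proof}
Every $k$-element subset lies in a subset $U$ with $2k-1$ elements. We can replace $z_s^m$ with $\prod_{s'\notin U}(z_s-z_{s'})$, a polynomial in $z_s$ of degree $n-2k+1$. For $S\subset U$, this gives the same equation with $m=0$ for the set $U$ in place of $\{1,\dots,n\}$. So we may assume $n=2k-1$.

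Define two operators on the span of all subsets by \eqref{gm}, \eqref{gp}, with $m=0$, with $Y_S$ in place of $Y_i$, and without the signs. By the computation in Lemma \ref{geom}, their commutator is $n-2|S|$. Hence they define a finite-dimensional $\mathfrak{sl}_2$-module. The lowering operator maps the space of weight $1$ onto the space of weight $-1$, and $\gamma$ vanishes on its image.
\end{proof}

\end{document}
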